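# Pointwise ergodic theorems along Hardy sequences: general tuples and a critical exponent

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\mathcal H$ be a Hardy field. After enlarging it, we may assume that it contains $\mathbb R$, $t$ and $\log t$. For $0\ne y\in\mathcal H$ put
$$\tau(y)=\lim_{t\to\infty}\frac{\log|y(t)|}{\log t}=\lim_{t\to\infty}\frac{ty'(t)}{y(t)}.$$
Call $y$ **slow** if it is unbounded and $\tau(y)=0$.

Let $T_1,\dots,T_m$ be commuting invertible measure-preserving maps of a $\sigma$-finite space $X$. For $a=(a_1,\dots,a_m)$ set
$$A_N^af(x)=\frac1N\sum_{n\le N}f\big(T_1^{\lfloor a_1(n)\rfloor}\cdots T_m^{\lfloor a_m(n)\rfloor}x\big).$$
Call $a$ **$p$-good** if, in every such system and for every $f\in L^p$, these averages converge a.e. and $\|\sup_N|A^a_Nf|\|_p\lesssim\|f\|_p$.

### Previous results

Polynomial tuples are $p$-good for $1<p<\infty$, by Bourgain's theorem and its extensions [B, MSZ]. O'Keeffe [O] proved the same for tuples in which the $\tau(a_i)$ are positive, finite and *distinct*, and no $a_i$ is comparable to an integer power of $t$. He obtained full variational estimates when $a_i\sim c_it^{\alpha_i}$ with distinct non-integers $\alpha_i>0$.

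For $m=1$, Boshernitzan and Wierdl [BW] treated functions growing strictly between $t^{k-1}$ and $t^k$, $k\ge2$. A single function at distance at least $t^\varepsilon$ from all polynomials is covered for $p=2$ by Boshernitzan, Kolesnik, Quas and Wierdl [BKQW] together with Bergelson, Mondal and Son [BMS, Theorem 1.8].

Closer to polynomials there is a gap. For $k\ge2$, the sequence $\lfloor n^k+\log^bn\rfloor$ is pointwise good in $L^2$ if $b>2^{k+1}-1$. It is bad if $0<b\le1$ or $0<b<2k/(k+2)$ [BKQW, Theorems 3.5–3.7]. Question 10.1 of [BKQW] asks about $\lfloor n^2+\log^2n\rfloor$. It is recorded as open in [BMS] (September 2026), whose Question 1.19 asks for the correct range of $b$.

### New results

**Theorem A.** *Let $a_1,\dots,a_m\in\mathcal H$ be $O(t^d)$, and let $V$ be their real span.*

1. *If $V+\mathbb R[t]$ contains no slow function, then $a$ is $p$-good for all $1<p<\infty$.*
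2. *If $V$ contains a slow function, then a.e. convergence fails for an indicator function in some probability system.*

*In particular, for each $1<p<\infty$, the tuple $(t,\dots,t^d,a_1,\dots,a_m)$ is $p$-good if and only if $V+\mathbb R[t]$ contains no slow function.*

Part 1 allows equal growth rates, real polynomials and arbitrary linear dependences. It covers every tuple of finite sums of terms $ct^\alpha(\log t)^\beta$ with $\alpha>0$, for example
$$(t^{3/2},\ \sqrt2\,t^{3/2}+\pi t,\ t^2,\ t^2\log t).$$

Write $V^\rho(b_N)=\sup_{N_0<N_1<\cdots}(\sum_j|b_{N_{j+1}}-b_{N_j}|^\rho)^{1/\rho}$.

**Theorem B.** *Let $g_1,\dots,g_r\in\mathcal H$. Suppose that $0<\tau(g-q)<\infty$ for every nontrivial real combination $g$ of the $g_i$ and every $q\in\mathbb R[t]$. Let $a=(t,\dots,t^d,g_1,\dots,g_r)$, with $d\geq0$. Then*
$$\|V^\rho(A_N^af:N\ge1)\|_p\lesssim\|f\|_p\qquad(1<p<\infty,\ \rho>2).$$

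Every tuple in [O] satisfies this hypothesis, because the fastest term of $g$ cannot be cancelled. So Theorem B contains the convergence, maximal and variational theorems of [O], and gives full variation for the whole class considered there.

When neither part of Theorem A applies, the answer can depend on $p$. For $P\in\mathbb Z[t]$ of degree at least 2, define
$$\kappa=\kappa(P)=1+\text{the largest multiplicity of a complex root of }P'.$$

**Theorem C.** *Let $a=cP+\psi$, where $c\in\mathbb R\setminus\{0\}$, $\psi\in\mathcal H$, and $\log|\psi(t)|/\log\log t\to b\in(1,\infty)$.*

1. *If $\max(1,\kappa/b)<p<\infty$, then $a$ is $p$-good.*
2. *If $1\le p<\kappa/b$, there are a probability system and $0\le f\in L^p$ with $\limsup_NA_N^af=\infty$ a.e.*

Thus **$\lfloor n^2+\log^2n\rfloor$ is $p$-good for every $1<p<\infty$**, which answers [BKQW, Question 10.1]. In $L^2$, the sequence $\lfloor n^k+\log^bn\rfloor$ is good for $b>k/2$ and bad for $1<b<k/2$. This answers [BMS, Question 1.19(1)], and part (2) except at $b=k/2$. The endpoint $p=\max(1,\kappa/b)$ is not decided here.

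(Example 1.18 of [BMS] lists $k=2$, $0<b<2$ as bad, citing [BKQW, Theorem 3.6]. That theorem, as quoted in [BMS, Theorem 1.11], covers only $b\le1$.)

## 2. Conventions and quoted tools

We write $e(x)=e^{2\pi ix}$. The distance from $x$ to $\mathbb Z$ is $\|x\|_{\mathbb T}$, and $|\xi|$ is the sup norm of a vector. Constants $C,\delta>0$ may change from line to line. One symbol denotes a measure $\mu$, the operator $f\mapsto\int f(\cdot+y)\,d\mu(y)$, and its multiplier $\mu(\xi)=\int e(\xi\cdot y)\,d\mu(y)$. By Calderón's transference principle, maximal and variational bounds need only be proved on integer lattices.

**(W) Weyl's inequality** [GT, Proposition 4.3]. Let $I\subset[1,2M]$ be an interval and $R\ge2$. If $|\sum_{n\in I}e(\sum_{j\le d}\alpha_jn^j)|\ge M/R$, then some $1\le q\le R^C$ satisfies $\|q\alpha_j\|_{\mathbb T}\le R^CM^{-j}$ for $1\le j\le d$. We also use the standard bound $O(q^{-\delta})$ for normalized complete polynomial sums with denominator $q$.

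**(vdC) Van der Corput's inequality** (see [GK]). If $j\ge2$ and $0<\lambda\le|y^{(j)}|\le h\lambda$ on an interval $I\subset[M,2M]$, then
$$\Big|\sum_{n\in I}e(y(n))\Big|\lesssim_j hM\big(\lambda^\delta+M^{-\delta}+(\lambda M^j)^{-\delta}\big).$$

**(IW) The Ionescu–Wainger theorem**, in the form [KMSZ, Theorem 1.9]. Let $\mathcal R_Q$ be the set of $\theta\in\mathbb Q^D$ with least common denominator $q(\theta)\le Q$. Put
$$[G|m]_Q(\xi)=\sum_{\theta\in\mathcal R_Q}G(\theta)m(\xi-\theta),\qquad [m]_Q=[1|m]_Q.$$
Let $G$ be $1$ or the normalized complete exponential sum of an integer polynomial map $\mathbb Z^k\to\mathbb Z^D$. Let $v$ be an even integer, and let $m$ be a Hilbert-space-valued multiplier supported in $|\xi|\le(4vQ^v)^{-1}$. For $v'\le p\le v$, the norm of $[G|m]_Q$ on $\ell^p(\mathbb Z^D)$ is $\lesssim Q^{o(1)}$ times the norm of $m$ on $L^v(\mathbb R^D)$.

**(S) Sampling** [MSW, Corollary 2.1]. Let $m$ take values in a finite-dimensional Banach space and be supported in $|\xi|<1/(2Q)$. The $\ell^p(\mathbb Z^D)$ norm of $\sum_{\theta\in Q^{-1}\mathbb Z^D}m(\cdot-\theta)$ is $\lesssim_D$ the $L^p(\mathbb R^D)$ norm of $m$.

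We use two standard numerical inequalities (see [MSZ]). For $\rho\ge2$ and $N_1<N_2<\cdots$,
$$V^\rho(b_N:N\geq N_1)\lesssim V^\rho(b_{N_j})+\Big(\sum_jV^2(b_N:N_j\le N\le N_{j+1})^2\Big)^{1/2}.\tag{1}$$
The Rademacher–Menshov inequality states that
$$V^2(b_n:0\le n\le2^k)\lesssim\sum_{l=0}^k\Big(\sum_{0\le i<2^l}|b_{(i+1)2^{k-l}}-b_{i2^{k-l}}|^2\Big)^{1/2}.\tag{2}$$

## 3. Rounding and counterexamples

The first lemma is a version of the familiar suspension argument.

**Lemma 1.** *Let $1<p<\infty$, and let $a_1,\dots,a_m\in\mathcal H$ have at most polynomial growth. Suppose that:*

1. *for each $i$, either $a_i-q$ is bounded for some $q\in\mathbb Q[t]$, or $|a_i-q|/\log t\to\infty$ for all $q\in\mathbb Q[t]$;*
2. *for each $\varepsilon>0$ there are a $p$-good sequence $z:\mathbb N\to\mathbb Z^D$ and an affine map $\pi:\mathbb R^D\to\mathbb R^m$ with $\limsup_n|a(n)-\pi z(n)|<\varepsilon$.*

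*Then $a$ is $p$-good.*

*Proof.* If $a_i-q$ is bounded, it is eventually monotone and convergent, while $q(n)$ takes finitely many values mod 1. Without changing $\lfloor a_i(n)\rfloor$ for large $n$, we may therefore replace $a_i$ by a function $q+c$ that is never an integer on $\mathbb N$. Hypothesis 2 is preserved. In the other case, $a_i(n)$ is equidistributed mod 1 by Boshernitzan's theorem [Bo]. So for small $\varepsilon$, each set $\{n:\|a_i(n)\|_{\mathbb T}\le2\varepsilon\}$ has upper density at most $4\varepsilon$.

The group $\mathbb R^m$ acts on $X\times[0,1)^m$ by $U_w(x,u)=(T^{\lfloor u+w\rfloor}x,\{u+w\})$. Composing with the linear part of $\pi$ gives a $\mathbb Z^D$-action. Apply the goodness of $z$ to $(f\otimes1)\circ U_{\pi(0)}$. It follows that $A_N^{u+\pi z}f$ converges a.e. for a.e. $u$, and that
$$\int_{[0,1)^m}\big\|\sup_N|A_N^{u+\pi z}f|\big\|_p^p\,du\lesssim\|f\|_p^p.$$
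The vectors $\lfloor a(n)\rfloor-\lfloor u+\pi z(n)\rfloor$ lie in a fixed finite set $Z$. Applying the last bound to $\sum_{h\in Z}|f|\circ T^h$ gives the maximal inequality for $a$.

For bounded $f\in L^p$, choose $u\in[0,\varepsilon)^m$ for which convergence holds. The two integer sequences differ on a set of upper density $O(\varepsilon)$. Hence the limiting oscillation of $A_N^af$ is a.e. $O(\varepsilon\|f\|_\infty)$. Let $\varepsilon\to0$, and extend to all $f\in L^p$ by density. ∎

**Proof of Theorem A(1), given Theorem B.** Let $V_0\subset V$ consist of the functions at bounded distance from a polynomial. A basis $g_1,\dots,g_r$ of a complement of $V_0$ satisfies the hypothesis of Theorem B. Bounded Hardy functions converge, so
$$a(t)=\sum_{j=0}^dv_jt^j+\sum_iw_ig_i(t)+o(1)$$
for some $v_j,w_i\in\mathbb R^m$. Apply Lemma 1 with $z(n)=(n,\dots,n^d,\lfloor Mg_1(n)\rfloor,\dots,\lfloor Mg_r(n)\rfloor)$ and $M$ large. ∎

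Both counterexamples use $X=\prod_j\mathbb R/Q_j\mathbb Z$ with Haar measure, where $Q_j\to\infty$. If $\psi$ is slow, then $\psi(N+1)-\psi(N)\to0$. So when $Q_j$ is large:

$(*)$ *For each $x\in X$ there is $N$ such that $Q_j\le|\psi(N)|\le3Q_j$ and $x_j+\psi(N)$ is within $1$ of $0$ modulo $Q_j$.*

**Proof of Theorem A(2).** Let $\psi=\sum\lambda_ia_i$ be slow, and let $T_i$ add $\lambda_i$ to every coordinate. Then $T^{\lfloor a(n)\rfloor}$ adds $\psi(n)+O(1)$. Put $E_j=\{x:|x_j|\le4^{-j}Q_j\}$. For fixed $j$ we have $\psi(N/j)/\psi(N)\to1$. So if $Q_j$ is large enough, the $N$ in $(*)$ satisfies $A_N^a1_{E_j}(x)\ge1-1/j$.

The set $E=\bigcup_{j\ge2}E_j$ has measure at most $1/6$, and $\limsup A_N^a1_E=1$ everywhere. By bounded convergence, the averages cannot converge a.e. ∎

**Proof of Theorem C(2).** A nonconstant irreducible integer polynomial has a simple root modulo infinitely many primes. By Hensel's lemma, there is therefore a prime $\ell$ such that $P'$ has a root $\alpha\in\mathbb Z_\ell$ of multiplicity $\kappa-1$. Take $Q_j=|c|\ell^{j\kappa}$, and let $T$ add 1 to each coordinate. On the class $n\equiv\alpha\pmod{\ell^j}$, the number $cP(n)$ has a constant value $y_j$ modulo $Q_j$.

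L'Hôpital's rule gives
$$t\psi'(t)\log t/\psi(t)\to b.\tag{3}$$
Fix a small $\varepsilon>0$. For large $j$, the $N$ in $(*)$ then satisfies $|\psi(N)-\psi(N/2)|\le L_j:=Q_j^{1-1/b+\varepsilon}$, and $N/\ell^j$ is large. Put $f_j=j\ell^j1_{\{|x_j-y_j|\le L_j+2\}}$. The terms with $N/2<n\le N$ and $n\equiv\alpha\pmod{\ell^j}$ give $A_N^af_j(x)\ge j/3$. On the other hand,
$$\|f_j\|_p^p\lesssim j^p\ell^{j(p-\kappa/b+\kappa\varepsilon)},$$
which decays exponentially. Take $f=\sum f_j$. ∎

## 4. Dilations for spaces of Hardy functions

Diagonal dilations are not adapted to a pair such as $(t^2,t^2\log t)$. We obtain substitutes from a differential equation, an idea used for flat curves by Carbery, Vance, Wainger and Watson.

**Lemma 2.** *Let $E\subset\mathcal H$ be a real vector space of dimension $n\geq1$ whose nonzero elements satisfy $0<\tau<\infty$. There are $t_0,c,C>0$ and Euclidean norms $|\cdot|_t$ on $E$, for $t>0$, with the following properties for $y\ne0$.*

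**(a)** *$(t'/t)^c\le|y|_{t'}/|y|_t\le(t'/t)^C$ whenever $t\le t'$.*

**(b)** *$|y(t)|+|ty'(t)|\lesssim|y|_t$ for $t\ge t_0$.*

**(c)** *For $M\ge t_0$, the set $\{t\in[M,2M]:|y(t)|\le\gamma|y|_M\}$ is covered by $O(1)$ intervals of length $O(\gamma^{1/n}M)$.*

**(d)** *$|\int_M^{M'}e(y(t))\,dt|\lesssim M|y|_M^{-1/n}$ for $t_0\le M\le M'\le2M$.*

*Proof.* Write $\partial=t\,d/dt$. Choose $0\ne w\in E$ of slowest growth, and put $\lambda_1=\partial w/w$, so that $\lambda_1\to\tau(w)>0$.

If $y\in E\setminus\mathbb Rw$, then $h=y/w\to\pm\infty$, since otherwise some $y-cw$ would grow more slowly than $w$. Moreover $\tau(\partial h)=\tau(h)$. This is clear if $\tau(h)>0$. If $\tau(h)=0$, then $\tau(\partial h)\le0$, and strict inequality would make $h$ bounded.

Since $(\partial-\lambda_1)y=w\,\partial h$, the space $(\partial-\lambda_1)E$ has dimension $n-1$ and satisfies the same hypothesis. By induction,
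$$(\partial-\lambda_n)\cdots(\partial-\lambda_1)y=0\qquad(y\in E),\tag{4}$$
where the $\lambda_i\in\mathcal H$ have finite positive limits. As they are bounded Hardy functions, $\partial^k\lambda_i\to0$ for $k\ge1$.

Put $y_0=y$ and $y_i=(\partial-\lambda_i)y_{i-1}$. For $t\ge t_0$ define $|y|_t^2=\sum_{i<n}B^{2i}y_i(t)^2$. This is a norm, by uniqueness for (4). We have
$$\tfrac12\partial|y|_t^2=\sum_{i<n}\lambda_{i+1}B^{2i}y_i^2+O(|y|_t^2/B).$$
Taking $B$ and $t_0$ large gives (a) on $[t_0,\infty)$. For $t<t_0$, put $|y|_t=(t/t_0)^c|y|_{t_0}$.

Expanded in powers of $\partial$, equation (4) has bounded coefficients, and its constant coefficient has a nonzero limit. So for $t\ge t_0$,
$$|y|_t\asymp\sum_{i=0}^{n-1}|t^iy^{(i)}(t)|\asymp\sum_{i=1}^n|t^iy^{(i)}(t)|,\qquad|t^{n+1}y^{(n+1)}(t)|\lesssim|y|_t.$$
This gives (b). It also lets us split $[M,2M]$ into $O(1)$ intervals, on each of which $|y^{(i)}|\gtrsim M^{-i}|y|_M$ holds for some $0\le i<n$, and also for some $1\le i\le n$. The standard sublevel estimate gives (c). Van der Corput's integral lemma gives (d); when $i=1$, integrate by parts using the bound on $y''$. ∎

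## 5. Proof of Theorem B

By adding identity transformations we may increase $d$. So assume $d\geq2$ and $\tau(g_i)<d-1$ for all $i$. Put $D=d+r$. For $\xi\in\mathbb R^D$, let $y_\xi(t)=\xi\cdot a(t)$, and let $\bar\xi$ be the vector of the last $r$ coordinates of $\xi$.

Lemma 2 applies to $\{y_\xi\}$. Write $|\xi|_t=|y_\xi|_t$, so that $|\xi|\lesssim N^{-c}|\xi|_N$. For $N\ge2t_0$ define
$$S_N(\xi)=\frac1N\sum_{n\le N}e(y_\xi(n)),\qquad\Phi_N(\xi)=\frac1{N-t_0}\int_{t_0}^Ne(y_\xi(t))\,dt.$$
Lemma 2, summed over dyadic intervals, gives
$$|\Phi_N(\xi)-1|\lesssim|\xi|_N,\qquad|\Phi_N(\xi)|\lesssim|\xi|_N^{-\delta}.\tag{5}$$

### Exponential sums

**Lemma 3.** *There is $C$ such that the following holds for small $\varepsilon>0$ and large $N$. If $|\bar\xi|\le N$ and $|S_N(\xi)|\ge N^{-\varepsilon}$, then some $\theta\in\mathbb Q^d\times\{0\}$ satisfies $q(\theta)\le N^{C\varepsilon}$ and $|\xi-\theta|_N\le N^{C\varepsilon}$.*

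*Proof.* Some $M\in[N^{1-2\varepsilon},N]$ satisfies $|\sum_{M<n\le2M}e(y_\xi(n))|\gtrsim N^{-\varepsilon}M$.

The function $z=t^{d+1}y_\xi^{(d+1)}$ depends only on $\bar\xi$. If $z=0$ or $\tau(z)\le0$, then $d+1$ integrations show that $y_\xi$ is a polynomial plus $O(t^{o(1)})$, which forces $\bar\xi=0$. So Lemma 2 also applies to the space of these functions $z$.

Let $F$ be the norm of $z$ at time $M$, so that $F\lesssim NM^{d-1}$. If $F\neq0$, use (c) with $\gamma=N^{-2r\varepsilon}$, and use (vdC) with $j=d+1$ on the remaining intervals. This gives
$$N^{-\varepsilon}\lesssim N^{-2\varepsilon}+\gamma^{-1}\big(M^{-\delta}+(\gamma F)^{-\delta}\big).$$
Hence $F\le N^{C\varepsilon}$ in all cases.

Let $u$ be the Taylor polynomial of $y_\xi$ of degree $d$ at $M$. Then $|y_\xi'-u'|\lesssim F/M$ on $[M,2M]$. Partial summation shows that $e(u(n))$ has sum at least $MN^{-C\varepsilon}$ in modulus on some subinterval. By (W), there is $\theta\in\mathbb Q^d\times\{0\}$ with $q(\theta)\le N^{C\varepsilon}$ and $|y'_{\xi-\theta}|\le N^{C\varepsilon}/M$ on $[M,2M]$.

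The function $y_{\xi-\theta}/(100N^{C\varepsilon})$ varies by at most $1/100$ on that interval. By (d), its norm at time $M$ is $O(1)$. Finish with (a). ∎

Fix a smooth $\eta$ with $1_{|\xi|\le1}\le\eta\le1_{|\xi|\le2}$, and an even $v$ with $v'<p<v$. Put $\eta_s(\xi)=\eta(2^{B(s+1)}\xi)$, where the integer $B$ is large in terms of $v$. For $\theta\in\mathbb Q^D$ with denominator $q$, let
$$G(\theta)=1_{\bar\theta\in\mathbb Z^r}\,\frac1q\sum_{n\le q}e(\theta_1n+\dots+\theta_dn^d).$$
This is the complete sum of the map $(n,h)\mapsto(n,\dots,n^d,h)$ on $\mathbb Z^{1+r}$, and it is $O(q^{-\delta})$. Define
$$\Lambda_N(\xi)=\sum_{s\ge0}\ \sum_{2^{s-1}<q(\theta)\le2^s}G(\theta)\,(\Phi_N\eta_s)(\xi-\theta).$$

**Lemma 4.** *The multiplier $m_N$ of $A_N^a$ on $\mathbb Z^D$ satisfies $\sup_\xi|m_N(\xi)-\Lambda_N(\xi)|\lesssim N^{-\delta}$.*

*Proof.* By periodicity, assume $|\bar\xi|\le1/2$. Fix a small $\varepsilon$. Lemma 3 gives
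$$|S_N(\zeta)|\le N^{-\varepsilon}\quad\text{whenever }N^{-c/2}\le|\bar\zeta|\le N.\tag{6}$$
We have
$$m_N(\xi)=\frac1N\sum_{n\le N}e(y_\xi(n))\prod_ie(-\bar\xi_i\{g_i(n)\}).$$
Replace each function $x\mapsto e(-\bar\xi_i\{x\})$ by its Fejér mean of order $H=\lfloor N^{\varepsilon/(2r+2)}\rfloor$. This mean is bounded by 1 and has constant coefficient $1+O(|\bar\xi|)$. It is within $O(H^{-1/2})$ of the function wherever $\|x\|_{\mathbb T}\ge H^{-1/2}$.

By (6) and the Erdős–Turán inequality, only a proportion $O(N^{-\delta})$ of the $n\le N$ have $\|g_i(n)\|_{\mathbb T}<H^{-1/2}$. Expanding the product and using (6) on each term gives $m_N=S_N+O(N^{-\delta})$.

Let $R=N^{C\varepsilon}$ as in Lemma 3. Call $\theta\in\mathbb Q^d\times\{0\}$ *close* if $q(\theta)\le R$ and $|\xi-\theta|_N\le R$. For small $\varepsilon$ there is at most one close point, and its cutoff in $\Lambda_N$ equals 1. Each $s$ contributes at most one term to $\Lambda_N(\xi)$. So by (5), the points that are not close contribute $O(R^{-\delta})$ in total.

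If there is no close point, then $|S_N(\xi)|\le N^{-\varepsilon}$. If $\theta$ is close, then $y_{\xi-\theta}$ has total variation $O(R)$ on $[t_0,N]$, by (a) and (b). Splitting into residue classes gives $S_N(\xi)=G(\theta)\Phi_N(\xi-\theta)+O(R^2/N)$. ∎

### Estimates on $\mathbb R^D$

For $k\in\mathbb Z$ let $\Gamma_k(\xi)=\exp(-|\xi|_{2^k}^2)$. For $\rho>2$, the operators
$$V^\rho(\Gamma_kf)\quad\text{and}\quad\Big(\sum_i|(\Gamma_{k_{i+1}}-\Gamma_{k_i})f|^2\Big)^{1/2}\tag{7}$$
are bounded on every $L^u$, $1<u<\infty$, uniformly over increasing sequences $(k_i)$.

This follows from Rota's dilation argument. By (a), $\Gamma_k^{1/2}$ is the law of $Z_k$, where $(Z_k)$ has independent centred Gaussian increments. On a finite range of indices $k\le n$, put $M_k(x)=(\Gamma_k^{1/2}f)(x+Z_n-Z_k)$. For each $x$ this is a martingale as $k$ decreases, and $\Gamma_kf(x)=\mathbb E\,M_k(x-Z_n)$. Jensen's inequality and translation invariance now reduce (7) to the inequalities of Lépingle and Burkholder.

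For $2^k\ge2t_0$, $l\geq0$ and $0\le i<2^l$, put
$$\sigma^l_{k,i}=\Phi_{2^k(1+(i+1)2^{-l})}-\Phi_{2^k(1+i2^{-l})}.$$
Put also $\sigma^{-1}_{k,0}=\Phi_{2^k}-\Gamma_k$, and let $\mathcal S_lf=(\sum_{k,i}|\sigma^l_{k,i}f|^2)^{1/2}$ for $l\ge-1$.

**Lemma 5.** *$\|\mathcal S_lf\|_u\lesssim2^{-\delta_ul}\|f\|_u$ for $1<u<\infty$, with $\delta_u>0$.*

*Proof.* We use the bootstrap of Duoandikoetxea and Rubio de Francia [DR]. As measures, $\sum_i|\sigma^l_{k,i}|\lesssim\mu_k:=\Phi_{2^{k+1}}+\Gamma_k$, and each $\sigma^l_{k,i}$ has total variation $O(2^{-l})$. Together with (5), this gives
$$\sum_i|\sigma^l_{k,i}(\xi)|^2\lesssim\max_i|\sigma^l_{k,i}(\xi)|\lesssim\min\big(2^{-l},|\xi|_{2^k},|\xi|_{2^k}^{-\delta}\big).$$
Let $\Delta_k=\Gamma_{k-1}-\Gamma_k$ and $\mathcal S_{l,j}f=(\sum_{k,i}|\sigma^l_{k,i}\Delta_{k+j}f|^2)^{1/2}$. Then $\mathcal S_l\le\sum_{j\in\mathbb Z}\mathcal S_{l,j}$. Plancherel's theorem and (a) give $\|\mathcal S_{l,j}\|_{2\to2}\lesssim2^{-\delta(l+|j|)}$. This proves the case $u=2$.

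Suppose the lemma holds for some $u\le2$. By the case $l=-1$ and (7), $\sup_k\mu_k|f|$ is bounded on $L^u$. So the map $(f_k)\mapsto(\mu_kf_k)$ is bounded on $L^u(\ell^\infty)$, and trivially on $L^1(\ell^1)$. It is therefore bounded on $L^w(\ell^2)$, where $2/w=1+1/u$. By duality and reflection it is bounded on $L^{w'}(\ell^2)$.

Since $\mathcal S_{l,j}f\lesssim(\sum_k(\mu_k|\Delta_{k+j}f|)^2)^{1/2}$, (7) bounds $\mathcal S_{l,j}$ uniformly on $L^w$ and $L^{w'}$. Interpolation with the $L^2$ bound proves the lemma for all exponents in $(w,w')$. Iterating covers $(1,\infty)$. ∎

### Estimates on $\mathbb Z^D$

We follow the usual scheme for polynomial averages (see [MSZ]). Factor
$$\Lambda_N=\sum_s\mathcal G_s\,[\Phi_N\eta_s]_{2^s},\qquad\mathcal G_s=[G|\eta_s(\cdot/2)]_{2^s}-[G|\eta_s(\cdot/2)]_{2^{s-1}}.$$
The operator $\mathcal G_s$ has norm $O(2^{-\delta s})$ on $\ell^2$. By (IW) and interpolation, the same holds on each $\ell^u$ with $v'<u<v$. By (IW) again, $\Lambda_N$ is uniformly bounded on these spaces. Interpolating with Lemma 4 gives
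$$\|A_N^a-\Lambda_N\|_{p\to p}\lesssim N^{-\delta}.\tag{8}$$

We claim that
$$\big\|V^\rho([\Phi_N\eta_s]_{2^s}f:N\ge4t_0)\big\|_p\lesssim2^{o(s)}\|f\|_p.\tag{9}$$
By (1) with $N_j=2^j$, (2), Lemma 5 and (IW), it is enough to prove this for the sequence $[\Gamma_k\eta_s]_{2^s}f$. Let $k_s=C4^s$ with $C$ large.

For $k\le k_s$, inequality (2) produces $O(s+1)$ square functions. Each is controlled by (7) and (IW).

For $k\ge k_s$, put $Q_s=2^{B(s+1)}(2^s)!$ and replace $\eta_s$ by $\eta(16Q_s\cdot)$. The error has $\ell^2$ norm at most $\exp(-\delta2^{2ck}Q_s^{-2})\le2^{-k}$. Its kernel has $\ell^1$ norm $O(2^{(D+1)s})=O(k^{D+1})$. So the $\ell^p$ norms of the errors are summable in $k$, uniformly in $s$. The new multiplier equals
$$[\eta(16Q_s\cdot)]_{2^s}(\xi)\sum_{\theta\in Q_s^{-1}\mathbb Z^D}\Gamma_k(\xi-\theta)\,\eta(8Q_s(\xi-\theta)).$$
Apply (IW) to the first factor, and (S) with (7) to the second. This proves (9).

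Summing over $s$ shows that $V^\rho(\Lambda_Nf)$ is bounded on $\ell^p$. Finally, apply (1) to $A_N^af$ with $N_j=j^J$ and $J$ large. Along this sequence the errors (8) are summable, which bounds the long variation. Since $\|A^a_{N+1}-A^a_N\|_{p\to p}\le2/N$, the variation on $[N_j,N_{j+1}]$ has norm $O(\|f\|_p/j)$. The square sum of these variations has norm $\lesssim(\sum_jj^{-u})^{1/u}\|f\|_p$, where $u=\min(p,2)>1$. Theorems B and A are proved. ∎

## 6. An arithmetic hypercontractive inequality

From now on $P\in\mathbb Z[t]$ has degree $d\ge2$, and $G(\theta)=q^{-1}\sum_{n\le q}e(\theta P(n))$, where $q=q(\theta)$. The main estimate behind Theorem C is Proposition 7. Its proof combines an $\ell$-adic form of the damping method of Sogge–Stein and Cowling–Mauceri with tensorization in the manner of Bonami.

Let $R\in\mathbb Z[t]$ be squarefree with the same complex roots as $P'$. For a prime $\ell$ and $\Re z>0$, let $\mu_{\ell,z}$ be the image under $P$ of the measure $|R(x)|_\ell^{\kappa z/2-1}dx$ on $\mathbb Z_\ell$. For $z=2/\kappa$ its Fourier coefficients are the values $G(h/\ell^k)$.

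**Lemma 6.** *The following hold uniformly in $\ell$.*

1. *$\mu_{\ell,z}$ has total variation $O_\sigma(1)$ for $0<\sigma\le\Re z\le1$.*
2. *If $\Re z=1$, $k\ge1$ and $\ell\nmid h$, then $|\mu_{\ell,z}(h/\ell^k)|\lesssim\ell^{-k/2}$.*

*Proof.* We use the following fact. Let $F\in\mathbb Z_\ell[x]$, and suppose $|F'|_\ell\ge\ell^{-i}$ on a residue class $U$ modulo $\ell^{i+1}$. Then
$$\int_Ue(hF(x)/\ell^k)\,dx=0\qquad(k\ge2i+2).\tag{10}$$
Indeed, on each class modulo $\ell^{k-i-1}$, Taylor's formula shows that the integrand is a constant times a nontrivial character.

Suppose first that $\ell>d$, and that $\ell$ divides neither the leading coefficients of $P$ and $R$ nor the discriminant of $R$. Where $R$ is a unit, so is $P'$. This region omits at most $d$ classes modulo $\ell$. It contributes zero for $k\ge2$ by (10), and $O(\ell^{-1/2})$ for $k=1$ by Weil's bound.

Each remaining class contains exactly one root $\alpha\in\mathbb Z_\ell$ of $R$, and on it $|R(x)|_\ell=|x-\alpha|_\ell$. Let $n\le\kappa$ be the order of vanishing of $P-P(\alpha)$ at $\alpha$. Consider the shell $x=\alpha+\ell^ju$, with $j\ge1$ and $u$ a unit. The weight is constant on it, and its weighted mass is $O(\ell^{-j\kappa\Re z/2})$. Summing over $j$ proves assertion 1.

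On this shell $P(x)=P(\alpha)+\ell^{jn}F_j(u)$, where $F_j(u)$ is congruent modulo $\ell$ to a unit times $u^n$. The mean of $e(hP/\ell^k)$ over the shell is therefore:

- zero if $k-jn\ge2$, by (10);
- $O(\ell^{-1/2})$ if $k-jn=1$, by Weil's bound;
- at most 1 in modulus if $k-jn\le0$.

For $\Re z=1$ the mass of the shell is $O(\ell^{-jn/2})$. Summing proves assertion 2.

For the finitely many other primes, constants may depend on $\ell$. Remove small discs about the roots of $R$ in $\mathbb Z_\ell$. On the compact remainder, $|P'|_\ell$ is bounded below and the weight is locally constant. By (10), this part contributes zero for large $k$.

On the shells in the discs, $|R|_\ell$ is a constant times $\ell^{-j}$, and $|F_j'(u)|_\ell$ is a positive constant. So the same mass bound holds, and (10) removes all shells with $k-jn\ge C$. The other shells have total mass $O(\ell^{-k/2})$ when $\Re z=1$. ∎

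Let $\Omega=\mathbb Z/Q!\,\mathbb Z$ with uniform probability measure. Below, sums over $\theta$ run over $\mathcal R_Q$ modulo 1.

**Proposition 7.** *For each small $\varepsilon>0$ there are an even integer $v>1/\varepsilon$ and a real $u\in[2,v)$, with $|1/u-1/\kappa|<\varepsilon$, for which the following holds. Let $L\ge1$, and let $\nu$ be a probability measure on $\mathbb Z$ with $|\nu(\theta)|\lesssim(L\|\theta\|_{\mathbb T})^{-1}$. Then*
$$\Big\|\sum_{\theta\ne0}G(\theta)\nu(\theta)c_\theta e(\theta x)\Big\|_{L^v(\Omega)}\lesssim Q^{o(1)}L^{-1/\kappa+\varepsilon}\Big\|\sum_\theta c_\theta e(\theta x)\Big\|_{L^u(\Omega)}.$$

*Proof.* Write $\Omega=\prod_\ell\Omega_\ell$ by the Chinese remainder theorem. Let $\mathbb E_\ell$ average over coordinate $\ell$, and let $S_{\ell,z}=\mu_{\ell,z}(I-\mathbb E_\ell)$ act in that coordinate. Define $T_{j,z}$ by
$$\prod_\ell(\mathbb E_\ell+wS_{\ell,z})=\sum_jw^jT_{j,z}.$$
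Then $T_{j,2/\kappa}$ has multiplier $G(\theta)1_{\omega(q(\theta))=j}$, where $\omega$ counts distinct prime factors. Fix a small $\sigma>0$ and a large even $v$.

*Step 1: an $L^v\to L^v$ bound for $\sigma\le\Re z\le1$.* For complex $h$ we have $|1+h|^v-1-v\Re h\asymp_v|h|^2+|h|^v$. So every function $h$ of mean zero on $\Omega_\ell$ satisfies
$$\|1+h\|_v^v-1\asymp_v\|h\|_2^2+\|h\|_v^v.$$
By Lemma 6, $S_{\ell,z}$ is uniformly bounded on $L^2$ and $L^v$. It annihilates constants, and its range has mean zero. Hence $\mathbb E_\ell+wS_{\ell,z}$ is a contraction on $L^v$ for $|w|\le w_0$, where $w_0>0$ is independent of $\ell$ and $z$. The product is then a contraction, and Cauchy's formula gives
$$\|\nu T_{j,z}\|_{v\to v}\le w_0^{-j}.\tag{11}$$

*Step 2: an $L^2\to L^v$ bound for $\Re z=1$ and $j\ge1$.* Let $F_q$ denote the part of a function $F$ whose frequencies have denominator exactly $q$.

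A martingale with initial term $d_0$ and differences $d_k$ satisfies
$$\Big\|\sum_k d_k\Big\|_v^2\le\|d_0\|_v^2+(v-1)\sum_{k\ge1}\|d_k\|_v^2$$
by [RX]. Apply this to the filtration that knows all coordinates other than $\ell$ and reveals coordinate $\ell$ modulo $1,\ell,\ell^2,\dots$. Doing so for each prime in turn gives
$$\|F\|_v^2\le\sum_q(v-1)^{\omega(q)}\|F_q\|_v^2.$$

Take $F=\nu T_{j,z}f$. Only $q$ with $\omega(q)=j$ occur, and there the multiplier of $T_{j,z}$ is at most $C^jq^{-1/2}$ by Lemma 6. Also
$$\sum_{h=1}^{q-1}|\nu(h/q)|^2\lesssim\sum_{h\ge1}\min\big(1,(q/Lh)^2\big)\lesssim q/L.$$
The Cauchy–Schwarz inequality gives $\|F_q\|_\infty\le C^jL^{-1/2}\|f_q\|_2$. Therefore
$$\|\nu T_{j,z}\|_{2\to v}\le C^jL^{-1/2}.\tag{12}$$

*Step 3: interpolation.* The family $\nu T_{j,z}$ is bounded and analytic on the strip $\sigma\le\Re z\le1$. Stein's interpolation theorem, applied to (11) and (12), gives
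$$\|\nu T_{j,2/\kappa}\|_{u\to v}\le C^jL^{-\vartheta/2},\qquad\vartheta=\frac{2/\kappa-\sigma}{1-\sigma},\quad\frac1u=\frac{1-\vartheta}v+\frac\vartheta2.$$
For $\kappa=2$ this is just (12). Both $\vartheta/2$ and $1/u$ tend to $1/\kappa$ as $\sigma\to0$ and $v\to\infty$. Finally, sum over $1\le j\le\max_{q\le Q}\omega(q)=o(\log Q)$. ∎

## 7. Proof of Theorem C(1)

For a nonzero integer $J$,
$$cP+\psi=(c/J)\big(JP+\lfloor J\psi/c\rfloor\big)+O(1/|J|),$$
and $\kappa(JP)=\kappa(P)$. By Lemma 1, with a suitable sign of $J$, it is enough to treat $P(n)+\lfloor\psi(n)\rfloor$ with $\psi\to+\infty$.

Fix $1<\lambda\le2$ and let $N_k=\lambda^k$. Let $B_k$ be the law of $P(n)+\lfloor\psi(n)\rfloor$ for a uniform integer $n\in(N_k,N_{k+1}]$. Let $B_k^0$ be the law of $\lfloor P(t)\rfloor$ for a uniform real $t$ in that interval. Put $D_k=B_k-B_k^0$. We shall prove, for large $K$, that
$$\Big\|\sup_{K\le k<2K}|D_kf|\Big\|_{\ell^p}\lesssim K^{-\delta}\|f\|_{\ell^p}\qquad(\max(1,\kappa/b)<p<\infty).\tag{13}$$

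This suffices. The weights of $B_k^0$ are supported within $O(N_k^d)$ of the origin, and as a sequence they have total variation $O(N_k^{-d})$. By partial summation, in any system $B_k^0f$ converges a.e. to the Birkhoff limit, and it is dominated by the ergodic maximal function. Summing (13) over dyadic $K$ gives a.e. convergence and a maximal inequality for $B_kf$. The same then holds for the full averages at the times $N_k$. Taking $f\ge0$ and letting $\lambda\downarrow1$ gives the theorem.

By interpolation with the trivial $\ell^\infty$ bound, we may assume $p<\kappa$ in (13). From now on $K\le k<2K$. By (3), there is a number $L=K^{b-1+o(1)}$ with $t\psi'(t)\asymp L$ on $[N_K,N_{2K}]$.

### Step 1: the multipliers

Fix a large $A$, and let $Q=K^B$ with $B$ large in terms of $A$. The interval $(N_k,N_{k+1}]$ splits into $O(L)$ intervals on which $\lfloor\psi\rfloor$ is constant. Apply (W) on these intervals, and note that $|B_k^0(\xi)|\lesssim(N_k^d\|\xi\|_{\mathbb T})^{-1}$. It follows that $|D_k(\xi)|\lesssim K^{-A}$ unless $\xi$ is within $QN_k^{-d}$ of $\mathcal R_Q$.

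Now let $\xi=\theta+\beta$ with $\theta\in\mathcal R_Q$ and $|\beta|\le QN_k^{-d}$. Split the same intervals into residue classes modulo $q(\theta)$. This gives
$$D_k(\xi)=1_{\theta\notin\mathbb Z}\,G(\theta)I_k(\theta,\beta)+O(N_k^{-1/2}),\tag{14}$$
where, with $c_d$ the leading coefficient of $P$,
$$I_k(\theta,\beta)=\frac1{N_{k+1}-N_k}\int_{N_k}^{N_{k+1}}e\big(\beta c_dt^d+\theta\lfloor\psi(t)\rfloor\big)\,dt.$$

Use the boundedly convergent expansion $e(\theta\lfloor y\rfloor)=\sum_h\gamma_he((\theta+h)y)$, valid for $y\notin\mathbb Z$, in which $|\gamma_h|\le\|\theta\|_{\mathbb T}/|\theta+h|$. Since $\tau(t\psi')=0$, the second derivative of $x\mapsto\psi(x^{1/d})$ has size $\asymp L/x^2$. Apply the second derivative test in the variable $x=t^d$, or the first derivative test when $\beta=0$. Summing over $h$ gives
$$|I_k(\theta,\beta)|\lesssim(L\|\theta\|_{\mathbb T})^{-1/2},\qquad|I_k(\theta,0)|\lesssim(L\|\theta\|_{\mathbb T})^{-1}.\tag{15}$$
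So the main term of (14) is $O(q^{-\delta}\min(1,(q/L)^{1/2}))$. As $b>1$, we obtain
$$\|D_k\|_{2\to2}\lesssim K^{-\delta}.\tag{16}$$

### Step 2: the arithmetic main term

Let $\nu_k$ be the law of $\lfloor\psi(t)\rfloor$ on $[N_k,N_{k+1}]$, so that $\nu_k(\theta)=I_k(\theta,0)$. Put $M=N_K$, which exceeds any fixed power of $Q$ when $K$ is large. Define
$$H_k(\xi)=\sum_{\theta\in\mathcal R_Q\setminus\mathbb Z}G(\theta)\nu_k(\theta)\,\eta(M(\xi-\theta)).$$

**Lemma 8.** *If $\max(1,\kappa/b)<p<\kappa$, then $\|\sup_k|H_kf_k|\|_p\lesssim K^{-\delta}\|\sup_k|f_k|\|_p$.*

*Proof.* Take $\varepsilon$ small and $u,v$ from Proposition 7, so that $v'<p<u$. Put $\gamma=1/u-1/v$.

Given $f$, let $c_\theta$ be the result of applying the multiplier $\eta(M\cdot)$ to $e(-\theta\cdot)f$. Put $F(y,x)=\sum_\theta c_\theta(y)e(\theta x)$ on $\mathbb Z\times\Omega$. For $n\in\{2,v\}$,
$$\sum_y|F(y,y)|^n=\sum_y\|F(y,\cdot)\|_{L^n(\Omega)}^n.\tag{17}$$
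To see this, expand both sides. A product of $n$ of the $c_\theta$ or their conjugates has spectrum within $2v/M$ of $\mathbb Z$. A nonintegral signed sum of $n$ of the fractions is at distance at least $Q^{-v}$ from $\mathbb Z$. So on both sides only the integral sums survive. The identity remains true if each $c_\theta$ is multiplied by a constant.

The diagonal $F(y,y)$ equals $[\eta(M\cdot)]_Qf(y)$. So (17), (IW) and interpolation give $\|F\|_{L^u(\mathbb Z\times\Omega)}\le K^{o(1)}\|f\|_u$.

The function $F$ is reproduced by the multiplier $\eta(M\cdot/2)$ in the variable $y$. Minkowski's and Young's inequalities therefore give $\|F\|_{\ell^v(L^u)}\lesssim M^{-\gamma}\|F\|_{\ell^u(L^u)}$.

Now use (17) for $H_kf$, and apply Proposition 7 for each $y$; its hypothesis holds by (15). We obtain
$$\|H_k\|_{u\to v}\le K^{o(1)}L^{-1/\kappa+\varepsilon}M^{-\gamma}.$$
By duality and reflection, the same bound holds from $\ell^{v'}$ to $\ell^{u'}$. By interpolation it holds from $\ell^p$ to $\ell^w$, where $1/w=1/p-\gamma$.

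Put $f^*=\sup_k|f_k|$, and partition $\mathbb Z$ into intervals $I$ of length $\lceil MK^\varepsilon\rceil$. For every $J$, all the kernels of the $H_k$ are bounded by $C_JQ^2M^{-1}(1+|y|/M)^{-J}$. So on $I$, the terms $H_k(f_k1_{\mathbb Z\setminus3I})$ are dominated by the convolution of $f^*$ with one fixed kernel of mass $O(K^{-1})$. For the remaining terms, Hölder's inequality gives
$$\begin{aligned}\big\|\sup_k|H_k(f_k1_{3I})|\big\|_{\ell^p(I)}&\le|I|^\gamma\Big(\sum_k\|H_k(f_k1_{3I})\|_w^w\Big)^{1/w}\\&\lesssim K^{1/w+O(\varepsilon)}L^{-1/\kappa}\|f^*\|_{\ell^p(3I)}.\end{aligned}$$
The factor is $K^{1/p-b/\kappa+O(\varepsilon)}$. Its exponent is negative for small $\varepsilon$, because $p>\kappa/b$. Sum the $p$-th powers over $I$. ∎

### Step 3: conclusion

Set
$$\Pi_k=[\eta(N_k^d\cdot/Q)]_Q,\qquad\Pi_k^-=[\eta(K^{\log K}N_k^d\cdot)]_Q,\qquad\Delta_k=\Pi_k-\Pi_k^-.$$
On $\mathbb R$, the multiplier underlying $\Delta_k$ spans $O(\log^2K)$ dyadic scales. So Littlewood–Paley theory, (2) and (IW) give
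$$\big\|\sup_k|\Pi_k^-f|\big\|_u+\Big\|\Big(\sum_k|\Delta_kf|^2\Big)^{1/2}\Big\|_u\le K^{o(1)}\|f\|_u\qquad(1<u<\infty).\tag{18}$$
Decompose
$$D_k=D_k(I-\Pi_k)+(D_k-H_k)\Pi_k^-+H_k\Pi_k^-+D_k\Delta_k.$$

The first term has norm $O(K^{-A})$ on $\ell^2$, and norm $K^{o(1)}$ on each $\ell^u$, $1<u<\infty$. By (14), the second has norm $O(K^{-\log K})$ on $\ell^2$, and its kernel has $\ell^1$ norm $K^{O(1)}$. For large $A$, both terms therefore have $\ell^p$ norm $O(K^{-2})$ and can be summed over $k$. Lemma 8 and (18) control the third term. Hence
$$\big\|\sup_k|D_kf|\big\|_p\lesssim K^{-\delta}\|f\|_p+\big\|\sup_k|D_k\Delta_kf|\big\|_p.\tag{19}$$

Suppose $p\ge2$. By (16) and interpolation, $\|D_k\|_{p\to p}\lesssim K^{-\delta}$. So the last term of (19) is $\lesssim K^{-\delta}(\sum_k\|\Delta_kf\|_p^p)^{1/p}$, and (18) proves (13).

For $p<2$ we use a bootstrap in the style of Nagel, Stein and Wainger. Choose $p_1$ with $\max(1,\kappa/b)<p_1<p$, and take $A$ so large that (19) also holds at $p_1$. Let $\mathfrak M\le2K$ be the norm of $f\mapsto\sup_k(B_k+B_k^0)|f|$ on $\ell^{p_1}$.

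The map $(f_k)\mapsto(D_kf_k)$ has norm at most 2 on $\ell^{p_1}(\ell^{p_1})$ and at most $\mathfrak M$ on $\ell^{p_1}(\ell^\infty)$. So it has norm $O(\mathfrak M^{1-p_1/2})$ on $\ell^{p_1}(\ell^2)$. By (18), (19) and the maximal inequality for $B_k^0$,
$$\mathfrak M\lesssim1+K^{o(1)}\mathfrak M^{1-p_1/2}.$$
Thus $\mathfrak M\le K^{o(1)}$.

Consequently, the map $f\mapsto(D_k\Delta_kf)_k$ has norm at most $K^{o(1)}$ from $\ell^{p_1}$ to $\ell^{p_1}(\ell^2)$. By (16) and (18), it has norm $O(K^{-\delta})$ from $\ell^2$ to $\ell^2(\ell^2)$. Interpolation gives a power saving at $p$, and (19) yields (13). Theorem C is proved. ∎
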